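\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
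\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cas}{Cas}

\begin{document}
\title{On the scalar curvature rigidity of\\ exotic spheres and biquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a compact Lie group with a bi-invariant metric, or a rationally
trivial principal bundle over a round sphere with small simply connected
fibres. Let a compact group act freely and isometrically on $Q$, with orbit
volume $v$ and $n$-dimensional quotient $(N,g_N)$. We prove that the metric
$v^{2/(n-1)}g_N$ is extremal for scalar curvature in the sense of Gromov, and
that it is rigid when $b_1(N)=0$.

It follows that Llarull's rigidity theorem for $1$-Lipschitz maps holds for a
suitable metric on every homotopy sphere of dimension $7$ or $8$, and on every
simply connected biquotient.
\end{abstract}

\section{Introduction}

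Let $N$ be a closed connected oriented Riemannian manifold. A \emph{comparison
map} is a smooth map $f:M\to N$ of nonzero degree, defined on a closed connected
oriented Riemannian manifold of the same dimension, such that $|df(X)|\le|X|$
for all $X\in TM$ and $w_2(M)=f^*w_2(N)$. The metric of $N$ is \emph{extremal}
if, for every comparison map, the inequality
\begin{equation}\label{ineq}
\scal_M\ge\scal_N\circ f
\end{equation}
can hold only as an equality. It is \emph{rigid} if \eqref{ineq} forces $f$ to
be a local isometry. Taking for $f$ the identity, we see that a rigid metric
cannot be enlarged without lowering its scalar curvature at some point. Gromov
\cite{Gr} posed the problem of deciding which closed manifolds carry extremal or
rigid metrics. Here we settle it for the homotopy spheres of dimensions $7$ and
$8$ and for biquotients.

Consider a Riemannian manifold $Q$ and a compact Lie group $H$ of isometries of
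$Q$, of one of the following two kinds.
\begin{enumerate}
\item[(A)] $Q=G$ is a compact connected Lie group with a bi-invariant metric,
and $H$ is a closed subgroup of $G\times G$, acting by left and right
translations.
\item[(B)] $Q$ is a principal $K$-bundle over the unit sphere $S^b$, $b\ge4$,
whose real characteristic classes vanish. The group $K\ne1$ is compact,
connected and simply connected, $\omega$ is any connection form, and the metric
is
\begin{equation}\label{geps}
g_\e=g_{S^b}+\e^2\langle\omega,\omega\rangle,\qquad 0<\e\le\e_0,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is an invariant inner product on the Lie
algebra of $K$ and $\e_0$ is the constant of Proposition \ref{bundle}. The group
$H$ is arbitrary.
\end{enumerate}
Assume that $H$ acts freely and that $N=Q/H$ is orientable, of dimension
$n\ge2$. Let $g_N$ be the quotient metric, and let $v:N\to\R$ be the volume of
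the orbits.

\begin{theorem}\label{main}
The metric
\begin{equation}\label{gstar}
g_*=v^{\frac2{n-1}}\,g_N
\end{equation}
is extremal. It is rigid in case {\rm(B)}, and also in case {\rm(A)} if
$b_1(N)=0$.
\end{theorem}

\begin{cor}\label{exotic}
Every homotopy sphere of dimension $7$ or $8$ carries a rigid metric.
\end{cor}

The prototype of these statements is the theorem of Llarull \cite{Ll} that the
round sphere is rigid. His proof twists the Dirac operator of $M$ by the
pull-back of a spinor bundle of $N$ and compares the terms in the Lichnerowicz
formula
\begin{equation}\label{lich}
D^2=\nabla^*\nabla+\tfrac14\scal_M+c(R),
\end{equation}
where $R$ is the curvature of the twisting bundle. Min-Oo \cite{MO} carried the
method over to Hermitian symmetric spaces. Goette and Semmelmann treated
K\"ahler metrics of nonnegative Ricci curvature \cite{GS1}, and metrics of
nonnegative curvature operator on manifolds of nonzero Euler characteristic
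\cite{GS2}. By adding a parallel $3$-form to the Dirac operator, Goette
\cite{Go} reached the normal homogeneous spaces of equal rank. In odd dimensions
the index can be replaced by a spectral flow, as in the work of Li, Su and Wang
\cite{LSW} and of B\"ar \cite{Ba}. Bettiol and Goodman \cite{BG} obtained
extremal metrics in dimension four from nonnegative sectional curvature.

An exotic sphere is neither homogeneous nor K\"ahler, and it has no metric of
nonnegative curvature operator (see \cite{BW}). So these results do not apply to
it, and we know of no earlier example of an extremal metric on an exotic sphere.
Case (A) includes the normal homogeneous spaces, for which $v$ is constant. We
claim no priority for that special case: our subject is the inhomogeneous
quotients and the bundles in (B).

The proof has three ingredients. The first is a family of Dirac operators with
one parameter for each fundamental representation of the group. Its curvature
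term is a difference of Casimir operators, as in Parthasarathy's formula
\cite{Pa}, and is estimated by comparing norms of weights.

The second ingredient is needed in case (B). Shrinking the fibres is the
classical way to obtain positive Ricci curvature on a bundle \cite{Po,Na}. For
rigidity an approximate estimate is useless, because \eqref{lich} has to be
exactly sharp when $f$ is the identity. We restore sharpness by adding to the
Dirac operator an endomorphism-valued form of odd degree, which makes the
relevant spinors both parallel and harmonic. Its existence follows from Schur's
lemma.

The third ingredient is the passage to the quotient. Pulling back the bundle
$Q\to N$ along $f$ produces a term containing second derivatives of $f$, over
which we have no control. The conformal factor in \eqref{gstar}, which is the
one used by Hsiang and Lawson \cite{HL} for invariant hypersurfaces, cancels
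this term.

The paper is arranged as follows. Section 2 fixes the notation. In Section 3 we
reduce rigidity to a pointwise inequality and an index computation. Section 4
contains the estimates on spin modules and treats Lie groups. Section 5, which
is the core of the argument, deals with the bundles in (B). Theorem \ref{main}
is proved in Section 6, together with a version for Perelman's weighted scalar
curvature. The applications are in Section 7.

\section{Setup}

Let $T$ be a Euclidean space of dimension $m$, identified with its dual, and let
$e_1,\dots,e_m$ be an orthonormal basis. A \emph{Clifford module} is a finite
dimensional Hermitian space $S$ with a linear map $c:T\to\mathfrak u(S)$ such
that $c(X)^2=-|X|^2$. We extend $c$ to $\Lambda T$ by sending a wedge product of
distinct basis vectors to the corresponding product. For a Hermitian space $E$
we extend it further to a map $\Lambda T\otimes\End E\to\End(S\otimes E)$. If
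$\alpha$ has odd degree, then
\begin{equation}\label{comm}
\{c(X),c(\alpha)\}=-2c(\iota_X\alpha),\qquad [c(X),c(\alpha)]=2c(X\wedge\alpha).
\end{equation}
We call an odd form $\alpha$ \emph{self-adjoint} if its coefficients are
skew-Hermitian in degrees $\equiv1$ and Hermitian in degrees $\equiv3$ modulo
$4$. Then $c(\alpha)$ is self-adjoint, and the property is preserved by
pull-back.

Suppose that $S$ is irreducible. If $m$ is odd, $c$ maps $\Lambda^{odd}T_\C$
bijectively onto $\End S$. If $m$ is even, it maps it bijectively onto the
endomorphisms reversing chirality. Any other irreducible module is isomorphic to
$(S,c)$ or $(S,-c)$. Hence an inequality between even elements of the Clifford
algebra, with coefficients in $\End E$, may be checked on $S\otimes E$.

The Lie algebra $\mathfrak{so}(T)$ acts on $S$ by
\[
\sigma_c(A)=\tfrac14\sum_{i,j}\langle Ae_i,e_j\rangle\,c(e_i)c(e_j).
\]
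A \emph{contraction} is a symmetric endomorphism $L$ of $T$ with $0\le L\le1$.
For a subspace $T_1\subset T$ we write $\tr_{T_1}(1-L)$ for the trace of the
compression of $1-L$ to $T_1$. If $f$ is a comparison map, we put
$L_f=(df\circ df^*)^{1/2}$. This is a contraction, and $df=L_f\circ O$ for some
linear isometry $O$.

Let $K$ be a compact connected simply connected Lie group, with an invariant
inner product on its Lie algebra $\fk$ and an orthonormal basis $\{\xi_k\}$. Let
$\varpi_1,\dots,\varpi_r$ be the fundamental weights and $\rho$ their sum. Denote
by $(\pi_j,V_j)$ the fundamental representations, and set
$V=V_1\otimes\dots\otimes V_r$. The Casimir operator $\Cas=-\sum\xi_k^2$ acts on
the irreducible module $V(\lambda)$ by $|\lambda+\rho|^2-|\rho|^2$. We use two
facts from \cite{Ko1,Ko2}. Under $\sigma_c\circ\ad$, every Clifford module of
$\fk$ is a sum of copies of $V(\rho)$. Moreover $\tr_\fk\Cas=24|\rho|^2$ (the
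formula of Freudenthal and de Vries), so that
\begin{equation}\label{scalK}
\scal_K=\tfrac14\sum_{k,l}|[\xi_k,\xi_l]|^2=6|\rho|^2 .
\end{equation}

A map $u:X\to U(l)$ defines by gluing a vector bundle on $X\times S^1$. We write
its Chern character as $l+[ds]\,\ch_{odd}(u)$. Let $G=K\times\TT^k$, and let
$\pi_{r+1},\dots,\pi_{r+k}$ be a basis of characters of the torus. By Hodgkin's
theorem \cite{Ho}, $K^*(G)$ is the exterior algebra on the classes of the maps
$\pi_j$. Since $H^*(G;\R)$ is an exterior algebra on $r+k$ generators, it follows
that
\begin{equation}\label{hodgkin}
\prod_{j=1}^{r+k}\ch_{odd}(\pi_j)\ \text{ is a nonzero element of }
H^{\dim G}(G;\R).
\end{equation}

Finally, for a metric $g$ and a function $\chi$ we set, following \cite{Pe},
\[
\cS(g,\chi)=\scal_g+2\Delta\chi-|d\chi|^2,\qquad
\Delta=\operatorname{div}\operatorname{grad}.
\]
The letters $a$ and $C$ denote positive constants, which may change from line to
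line.

\section{Twisted Dirac operators}

Let $P$ be a closed spin manifold with spinor bundle $S$. Let $E$ be a Hermitian
bundle on $P$ with a unitary connection of curvature $R$, let $D$ be the twisted
Dirac operator, and let $\alpha$ be a self-adjoint odd form with values in
$\End E$. For scalar $3$-forms the next formula is due to Bismut \cite{Bi}.

\begin{lemma}\label{weitz}
The connection $\nabla'_X=\nabla_X+c(\iota_X\alpha)$ on $S\otimes E$ is unitary,
and
\[
(D+c(\alpha))^2=\nabla'^*\nabla'+\tfrac14\scal_P+c(R)+c(d^\nabla\alpha)
+c(\alpha)^2+\sum_ic(\iota_{e_i}\alpha)^2 .
\]
\end{lemma}

\begin{proof}
Put $Z=c(\alpha)$ and $\theta_i=c(\iota_{e_i}\alpha)=-\half\{c(e_i),Z\}$. The
$\theta_i$ are skew-adjoint. In a frame that is parallel at the given point,
\begin{align*}
DZ+ZD&=\sum_i\bigl(c(e_i)(\nabla_iZ)-2\theta_i\nabla_i\bigr),\\
\nabla'^*\nabla'&=\nabla^*\nabla-\sum_i\bigl(2\theta_i\nabla_i+(\nabla_i\theta_i)
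+\theta_i^2\bigr).
\end{align*}
By \eqref{comm},
$\sum_i\bigl(c(e_i)\nabla_iZ+\nabla_i\theta_i\bigr)
=\half\sum_i[c(e_i),\nabla_iZ]=c(d^\nabla\alpha)$. Now use \eqref{lich}.
\end{proof}

Thus the only derivative of $\alpha$ that occurs is the exterior one, which
commutes with pull-back. Given data $(E,\nabla,\alpha)$ on a Riemannian manifold
$Q$ and a contraction $L$ of a tangent space of $Q$, set
\begin{equation}\label{K}
\cK(L)=\tfrac14\scal_Q+c(L^*R)+c(L^*d^\nabla\alpha)+c(L^*\alpha)^2
+\sum_ic(\iota_{e_i}L^*\alpha)^2 .
\end{equation}
For the data pulled back by a comparison map $f:P\to Q$, Lemma \ref{weitz} reads
\begin{equation}\label{pulled}
(D+c(f^*\alpha))^2=\nabla'^*\nabla'+\tfrac14(\scal_P-\scal_Q\circ f)+\cK(L_f),
\end{equation}
where the tangent spaces are identified by $O$.

A \emph{family} on $Q$ consists of a Hermitian bundle $\mathbf E$ on
$Q\times\TT^d$, with $\dim Q+d$ even, and of a unitary connection and a
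self-adjoint odd form on each slice $E_y$, depending smoothly on $y\in\TT^d$.
Our families will be piecewise smooth in each circle variable. They become smooth
when each circle is reparametrized so as to be stationary near the break points.

\begin{prop}\label{criterion}
Let $f:P\to Q$ be a comparison map with $P$ spin. Suppose that a family on $Q$
satisfies
\begin{equation}\label{index}
\int_{P\times\TT^d}\widehat A(P)\,f^*\ch(\mathbf E)\ne0,
\end{equation}
and that $\cK(L)\ge\delta(L)\ge0$ for all parameters, all points of $Q$ and all
contractions $L$, where $\delta$ is a scalar function. If
$\cS(g_P,\chi)\ge\scal_Q\circ f$ for some function $\chi$, then equality holds,
and $\delta(L_f)=0$ everywhere.
\end{prop}

\begin{proof}
Pull the family back to $P$. We first show that one of the operators
$D_y+c(f^*\alpha_y)$ has a kernel. Extend the connections to a unitary connection
on $f^*\mathbf E$, and multiply the flat metric of $\TT^d$ by $\ell^2$. The twisted
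Dirac operator of $P\times\TT^d$ plus $c(f^*\alpha)$ has the form
$D_1+\ell^{-1}D_2$, where $D_2$ differentiates along $\TT^d$, and $D_1$ acts on
each slice as a direct sum of copies of $\pm(D_y+c(f^*\alpha_y))$. By the
Atiyah--Singer theorem its index is \eqref{index}, so it has a kernel for every
$\ell$. The operator $D_1D_2+D_2D_1$ has order zero. If all the slice operators
were invertible, compactness of $\TT^d$ would give
\[
\|(D_1+\ell^{-1}D_2)\Psi\|^2\ge(a-C\ell^{-1})\|\Psi\|^2,
\]
which is impossible for large $\ell$.

Let $\psi\ne0$ lie in the kernel of a slice operator. Integrating by parts, as in
the weighted Lichnerowicz formula of \cite{Pe}, we get from \eqref{pulled}
\[
0=\int_P|\nabla'\psi+\half d\chi\otimes\psi|^2
+\tfrac14\bigl(\cS(g_P,\chi)-\scal_Q\circ f\bigr)|\psi|^2
+\langle\cK(L_f)\psi,\psi\rangle .
\]
The three terms are nonnegative, so each vanishes identically. In particular
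$e^{\chi/2}\psi$ is $\nabla'$-parallel and has no zeros. Both assertions follow.
\end{proof}

\section{Preparation on spin modules}

Let a compact Lie algebra $\fa$, with orthonormal basis $\{A_k\}$, act on $T$ and
on a Hermitian space $E$ by skew-adjoint maps. Let $T_1$ be the orthocomplement of
the fixed vectors in $T$. For a Clifford module $(S,c)$ put
\[
\cC_c=-\sum_k\bigl(\sigma_c(A_k)\otimes1+1\otimes A_k\bigr)^2\ \ge0,
\]
and let $\Pi_\fa$ be the orthogonal projection of $S\otimes E$ onto the
$\fa$-invariants. The following lemma passes from $L=1$ to an arbitrary
contraction.

\begin{lemma}\label{average}
Let $R\in\Lambda^2T\otimes\mathfrak u(E)$, $h\in\R$ and $\eta\ge0$. Suppose that
$h+c(R)\ge\eta\,\cC_c$ for every Clifford module. Then, for every contraction $L$,
\[
h+c(L^*R)\ge a\eta\,\bigl(1-\Pi_\fa+\tr_{T_1}(1-L)\bigr),
\]
where $a>0$ depends only on the two actions of $\fa$.
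\end{lemma}

\begin{proof}
Choose the basis so that $Le_i=\mu_ie_i$. Let $\epsilon_i=\pm1$ be independent
random signs with means $\mu_i$, and define a new Clifford action by
$c_\epsilon(e_i)=\epsilon_ic(e_i)$. Then $c(L^*R)$ is the expectation of
$c_\epsilon(R)$. Let $c^i$ be the action in which only the $i$-th sign is changed.
The actions $c$ and $c^i$ occur with probability at least $2^{-m}$ and
$2^{-m}(1-\mu_i)$ respectively. Hence
\begin{align*}
h+c(L^*R)&\ge2^{-m}\eta\Bigl(\cC_c+\sum_i(1-\mu_i)\cC_{c^i}\Bigr)\\
&\ge2^{-m}\eta\Bigl(\half\cC_c+\tfrac1{2m}\sum_i(1-\mu_i)(\cC_c+\cC_{c^i})\Bigr).
\end{align*}
We have $\cC_c\ge a(1-\Pi_\fa)$. Moreover
$\sigma_c(A)-\sigma_{c^i}(A)=c(e_i)c(Ae_i)$, which is $|Ae_i|$ times a unitary
operator. Therefore
\[
\cC_c+\cC_{c^i}\ge\half\sum_k|A_ke_i|^2\ge a|e_i'|^2,
\]
where $e_i'$ is the projection of $e_i$ to $T_1$. Since
$\sum_i(1-\mu_i)|e_i'|^2=\tr_{T_1}(1-L)$, the lemma follows.
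\end{proof}

Suppose now that $\fk$ is an orthogonal summand of $T$. Let
$R_j(X,Y)=\pi_j([X,Y])$ for $X,Y\in\fk$, and regard $R_j$ as a $2$-form on $T$
with values in $\mathfrak u(V)$. For $s\in[0,1]^r$ put $\tau_j=s_j-\half$ and
\[
\cK_\fk(L,\tau)=\tfrac32|\rho|^2-\sum_js_j(1-s_j)\,c(L^*R_j).
\]

\begin{lemma}\label{group}
We have $c(L^*R_j)\le6(\rho,\varpi_j)$ and
\[
\cK_\fk(L,\tau)\ge a\bigl(1-\Pi_\fk+\tr_\fk(1-L)+|\tau|^2\bigr).
\]
Moreover $\cK_\fk(1,0)\Pi_\fk=0$.
\end{lemma}

\begin{proof}
By invariance of the inner product,
\[
c(R_j)=2\sum_k\sigma_c(\ad\xi_k)\otimes\pi_j(\xi_k)
=\Cas_S+\Cas_{V_j}-\Cas_{S\otimes V_j}.
\]
Let $-\varpi_j^*$ be the lowest weight of $V_j$. The weight
$\nu_0=\rho-\varpi_j^*$ is dominant. Every highest weight $\nu$ of
$V(\rho)\otimes V_j$ is $\rho$ plus a weight of $V_j$, so $\nu-\nu_0$ is a sum of
positive roots. Hence
\[
|\nu+\rho|^2-|\nu_0+\rho|^2=(\nu-\nu_0,\nu+\nu_0+2\rho)\ge0,
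\]
and
\[
c(R_j)\le3|\rho|^2+|\varpi_j+\rho|^2-|2\rho-\varpi_j^*|^2=6(\rho,\varpi_j).
\]
Lemma \ref{average} with $\eta=0$ gives the first assertion.

Put $Y_j=6(\rho,\varpi_j)-c(R_j)$, so that $0\le Y_j\le C$. The highest weights of
$V$ are at most $\rho$ in the dominance order, so $\Cas_V\le3|\rho|^2$. Therefore
\begin{equation}\label{sumY}
\sum_jY_j=3|\rho|^2-\Cas_V+\cC_c\ge\cC_c .
\end{equation}
Since $s_j(1-s_j)=\frac14-\tau_j^2$, we have
\[
\cK_\fk(1,\tau)=\sum_j\Bigl(6(\rho,\varpi_j)\tau_j^2+(\tfrac14-\tau_j^2)Y_j\Bigr).
\]
This is at least $a|\tau|^2$, and also at least $\frac14\cC_c-C|\tau|^2$. A convex
combination of the two bounds gives $\cK_\fk(1,\tau)-a|\tau|^2\ge a\,\cC_c$, and
Lemma \ref{average} yields the second assertion. Finally, the invariants of
$S\otimes V$ lie in $S\otimes V(\rho)$, so they are killed by the left side of
\eqref{sumY}.
\end{proof}

We need the analogous estimate for the sphere. If $b$ is odd, let $W$ be the
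spinor bundle of $S^b$, with Clifford multiplication $\bar c$ and the connections
$\nabla^W+t\bar c$, $|t|\le\half$. If $b$ is even, let $W$ be one of the
half-spinor bundles $W^\pm$, and let $t=0$. On an orthonormal frame $\{X_i\}$ the
curvature is
\begin{equation}\label{Rt}
R^t(X_i,X_j)=-\half(1-4t^2)\,\bar c(X_i)\bar c(X_j),\qquad i\ne j.
\end{equation}
Suppose that a tangent space $\cH$ of $S^b$ is an orthogonal summand of $T$, and
put
\[
\cK_\cH(L,t)=\tfrac14b(b-1)+c(L^*R^t).
\]

\begin{lemma}\label{sphere}
We have $\cK_\cH(1,0)\Pi_{\mathfrak{so}(\cH)}=0$ and
\[
\cK_\cH(L,t)\ge a\bigl(1-\Pi_{\mathfrak{so}(\cH)}+\tr_\cH(1-L)+t^2\bigr).
\]
\end{lemma}

\begin{proof}
For the standard basis of $\mathfrak{so}(\cH)$,
\[
\cC_c=\half\sum_{i<j}\bigl(1-c(X_i)c(X_j)\otimes\bar c(X_i)\bar c(X_j)\bigr)
\le\half b(b-1).
\]
Hence
$\cK_\cH(1,t)=b(b-1)t^2+(1-4t^2)\cC_c\ge\half b(b-1)t^2+\frac14\cC_c$. Apply
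Lemma \ref{average}.
\end{proof}

\begin{prop}\label{lie}
Let $G$ be a compact connected Lie group with a bi-invariant metric, and let
$f:P\to G$ be a comparison map. If $\cS(g_P,\chi)\ge\scal_G$, then equality holds,
and at every point the image of $1-L_f$ lies in the centre of the Lie algebra.
\end{prop}

\begin{proof}
Pull back a finite covering of $G$ and pass to a component. We may thus assume
that $G=K\times\TT^k$. Let $\omega$ be the Maurer--Cartan form, and consider the
connections $d+s_j\pi_j(\omega)$, $s_j\in[0,1]$, for $1\le j\le r+k$. Their
curvature is $-s_j(1-s_j)R_j$ for $j\le r$, and zero for $j>r$. The two ends of
the $j$-th path are gauge equivalent by $\pi_j$. The tensor product of the
resulting loops, with $\alpha=0$, is a family on $G$ parametrized by $\TT^{r+k}$.

By \eqref{hodgkin}, the integral \eqref{index} is a nonzero multiple of $\deg f$.
By \eqref{scalK} and Lemma \ref{group},
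$\cK(L)=\cK_\fk(L,\tau)\ge a\tr_\fk(1-L)$. Proposition \ref{criterion} gives the
equality and $\tr_\fk(1-L_f)=0$. Since $1-L_f\ge0$, this operator vanishes on
$\fk$, and its image is orthogonal to $\fk$.
\end{proof}

\section{Principal bundles over spheres}

In this section $Q\to S^b$ is a bundle as in (B), and $\Omega$ is the curvature of
$\omega$. We prove the following result.

\begin{prop}\label{bundle}
There is an $\e_0>0$, depending only on $Q$, $\omega$ and the inner product on
$\fk$, with the following property. If $\e\le\e_0$, if $f:P\to(Q,g_\e)$ is a
comparison map, and if $\cS(g_P,\chi)\ge\scal_Q\circ f$, then equality holds and
$f$ is a local isometry.
\end{prop}

\subsection{The split connection}

Write $TQ=\cH\oplus\cV$. The horizontal bundle $\cH$ is the pull-back of $TS^b$.
We identify $\cV$ isometrically with $Q\times\fk$ by $\xi\mapsto\e^{-1}\xi^*$, where
$\xi^*$ is the fundamental vector field, and we put $U_k=\e^{-1}\xi_k^*$. The
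structure group of $TQ$ is then reduced to
\[
\Gamma=\mathrm{Spin}(b)\times K .
\]
In particular $Q$ is spin. Let $\nabla^0$ be the $\Gamma$-connection given by the
pull-back of the Levi-Civita connection of $S^b$ and by $\half\omega$. For
horizontal lifts $X,Y$ of vector fields on $S^b$, the Levi-Civita connection of
$g_\e$ satisfies
\begin{gather*}
\nabla_XY=\nabla^0_XY-\half\Omega(X,Y)^*,\qquad
\nabla_{\xi^*}\eta^*=\half[\xi,\eta]^*,\\
\nabla_X\xi^*=\nabla_{\xi^*}X\in\cH,\qquad
g_\e(\nabla_X\xi^*,Y)=\half\e^2\langle\Omega(X,Y),\xi\rangle .
\end{gather*}
In orthonormal frames this says that
\begin{equation}\label{LC}
\nabla=\nabla^0+\e\,\Theta(\Omega),
\end{equation}
where $\Theta:\Lambda^2\cH\otimes\fk\to T\otimes\mathfrak{so}(T)$ is a fixed
$\Gamma$-equivariant linear map and $T=\cH\oplus\fk$. We also have
\begin{equation}\label{scalQ}
\scal_Q=b(b-1)+6\e^{-2}|\rho|^2-\tfrac14\e^2\sum_{i,j}|\Omega(X_i,X_j)|^2,
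\end{equation}
and
\begin{equation}\label{vertical}
\nabla^0_{U_k}\Omega=-\half\e^{-1}[\xi_k,\Omega].
\end{equation}
The horizontal derivatives $\nabla^0_{X_i}\Omega$ do not depend on $\e$.

Let $E=W\otimes V$, with the connection that is $\nabla^W+t\bar c$ on the first
factor and $d+\sum_js_j\pi_j(\omega)$ on the second. Its curvature is
\begin{equation}\label{RE}
R=R^t-\e^{-2}\sum_js_j(1-s_j)R_j+\sum_js_j\pi_j(\Omega).
\end{equation}
At $(t,\tau)=(0,0)$ this is the connection induced by $\nabla^0$. Let $S$ be the
spinor bundle of $Q$, and let $I\subset S\otimes E$ be the subbundle of
$\Gamma$-invariant vectors. It is spanned by $\nabla^0$-parallel sections.

\subsection{The correction term}

Put $\theta_X=\sigma_c(\Theta_X(\Omega))$ and $\zeta=\sum_ic(e_i)\theta_{e_i}$. If
$\phi$ is a $\nabla^0$-parallel section of $I$, then at $(t,\tau)=(0,0)$ we have
\begin{equation}\label{defect}
\nabla_X\phi=\e\,\theta_X\phi,\qquad D\phi=\e\,\zeta\phi .
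\end{equation}
The next lemma allows us to remove both terms at once.

\begin{lemma}\label{correction}
There is a $\Gamma$-equivariant real linear map $\Omega\mapsto\alpha(\Omega)$, from
$\Lambda^2\cH\otimes\fk$ to the self-adjoint odd forms with values in $\End E$,
such that for all $\phi\in I$ and $X\in T$
\[
c(\alpha(\Omega))\phi=-\zeta\phi,\qquad c(\iota_X\alpha(\Omega))\phi=-\theta_X\phi .
\]
\end{lemma}

\begin{proof}
We work in one fibre. Consider the $\Gamma$-map
\[
(\C\oplus T_\C)\otimes I\to S\otimes E,\qquad (z,X)\otimes\phi\mapsto z\phi+c(X)\phi .
\]
The module $\C\oplus T_\C$ is a sum of pairwise inequivalent irreducible modules,
namely $\C$, $\cH_\C$ and the simple ideals of $\fk_\C$. Moreover $c(X)$ is
invertible for real $X\neq0$. Hence the map is injective. Let $I^+$ be its image.
We can define $Z_0(\Omega):I^+\to S\otimes E$ by
\[
Z_0\phi=-\zeta\phi,\qquad Z_0c(X)\phi=2\theta_X\phi+c(X)\zeta\phi .
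\]

Composing $Z_0(\Omega)$ with the orthogonal projection onto $I^+$, we obtain a
$\Gamma$-map $\Lambda^2\cH\otimes\fk\to\End I^+$. Both factors of $\Gamma$ act
nontrivially on every irreducible constituent of the source. The constituents of
$\End I^+$ with this property are those of $\cH_\C\otimes\fk_\C$. Since $b\ge4$, the
module $\cH_\C$ does not occur in $\Lambda^2\cH_\C$. So this map is zero, that is,
$Z_0$ takes its values in the orthocomplement of $I^+$.

Extend $Z_0$ by zero on that complement, and put $Z=Z_0+Z_0^*$. Then $Z$ is
self-adjoint and agrees with $Z_0$ on $I^+$. If $\dim Q$ is even, then $I$ is
stable under the chirality operator and $Z$ reverses chirality. In both parities,
therefore, $Z=c(\alpha)$ for a unique self-adjoint odd form $\alpha$. By
\eqref{comm},
$c(\iota_X\alpha)\phi=-\half(c(X)Z\phi+Zc(X)\phi)=-\theta_X\phi$.
\end{proof}

From now on $\alpha=\alpha(\Omega)$. We equip $E$ with the form $\e\kappa\alpha$,
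where
\[
\kappa=(1-4t^2)\prod_j(1-4\tau_j^2),
\]
and we denote the corresponding operator \eqref{K} by $\cK(L,t,\tau)$. At
$(t,\tau)=(0,0)$, by \eqref{defect} and Lemma \ref{correction}, every
$\nabla^0$-parallel section $\phi$ of $I$ satisfies $\nabla'\phi=0$ and
$(D+\e c(\alpha))\phi=0$. Lemma \ref{weitz}, applied on $Q$ itself, gives
\begin{equation}\label{sharp}
\cK(1,0,0)\,I=0\qquad\text{for every }\e>0 .
\end{equation}

\subsection{The pointwise estimate}

\begin{lemma}\label{estimate}
For all sufficiently small $\e$ we have $\cK(L,t,\tau)\ge a\tr(1-L)$, at all points
of $Q$ and for all $L,t,\tau$.
\end{lemma}

\begin{proof}
Assume $\e\le1$. The constants below do not depend on $\e$, $L$, $t$, $\tau$ or the
point of $Q$. By \eqref{LC} and \eqref{vertical},
$\e\,d^\nabla\alpha=\beta_1+\e^2\beta_2$, where
\begin{align*}
\beta_1={}&\e\sum_iX_i\wedge\bigl(\alpha(\nabla^0_{X_i}\Omega)+t[\bar c(X_i),\alpha]\bigr)\\
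&+\sum_kU_k\wedge\Bigl(-\half\alpha([\xi_k,\Omega])+\sum_j\tau_j[\pi_j(\xi_k),\alpha]\Bigr),\\
\beta_2={}&\sum_ie_i\wedge\Theta_{e_i}(\Omega)\,\alpha .
\end{align*}
Together with \eqref{scalQ} and \eqref{RE} this gives
\begin{equation}\label{split}
\cK(L,t,\tau)=\cK_\cH(L,t)+\e^{-2}\cK_\fk(L,\tau)+\cP(L,t,\tau),\qquad
\cP=\cA+\e^2\cB,
\end{equation}
where
\begin{align*}
\cA&=c\Bigl(L^*\Bigl(\sum_js_j\pi_j(\Omega)+\kappa\beta_1\Bigr)\Bigr),\\
\cB&=-\tfrac1{16}\sum_{i,j}|\Omega(X_i,X_j)|^2+\kappa\,c(L^*\beta_2)
+\kappa^2\Bigl(c(L^*\alpha)^2+\sum_ic(\iota_{e_i}L^*\alpha)^2\Bigr).
\end{align*}
These operators have the following properties.
\begin{enumerate}
\item $\cA$ is a polynomial in $(L,t,\tau)$ and $\cB$ is a polynomial in
$(L,\kappa)$, with uniformly bounded coefficients.
\item If $L$ commutes with $K$, then $\Pi_\fk\cA\Pi_\fk=0$. Indeed, $\cA$ then depends
linearly and $K$-equivariantly on the tensors $\Omega$ and $\nabla^0_{X_i}\Omega$.
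As $K$-modules these lie in a sum of copies of $\fk$, and $\fk$ has no invariants.
\item $\cP(1,0,0)$ is self-adjoint and vanishes on $I$, by \eqref{sharp} and Lemmas
\ref{group} and \ref{sphere}.
\end{enumerate}

Let $\phi\in S\otimes E$ be a unit vector. Let $\phi'$ be its component orthogonal
to $I$, and put $\phi''=(1-\Pi_\fk)\phi=(1-\Pi_\fk)\phi'$. Set
$\delta_\cH=\tr_\cH(1-L)$, $\delta_\cV=\tr_\fk(1-L)$ and
\[
\cE=|\phi'|^2+\delta_\cH+t^2+\e^{-2}\bigl(|\phi''|^2+\delta_\cV+|\tau|^2\bigr).
\]
The projections $\Pi_{\mathfrak{so}(\cH)}$ and $\Pi_\fk$ commute, and their product
is the projection onto $I$. By Lemmas \ref{group} and \ref{sphere}, the first two
terms of \eqref{split} therefore contribute at least $a\cE$ to
$\langle\cK\phi,\phi\rangle$. It suffices to prove that
\begin{equation}\label{small}
|\langle\cP(L,t,\tau)\phi,\phi\rangle|\le C\e\,\cE .
\end{equation}
We do so in three steps, using $|\phi''|\le\e\sqrt\cE$.

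Let $L_0$ be the direct sum of the compression of $L$ to $\cH$ and of the identity
of $\fk$. Since $1-L\ge0$, its off-diagonal block has norm at most
$\sqrt{\delta_\cH\delta_\cV}$. By property 1,
\[
\|\cP(L,t,\tau)-\cP(L_0,t,\tau)\|\le C\bigl(\delta_\cV+\sqrt{\delta_\cH\delta_\cV}\bigr)
\le C\e\,\cE .
\]

Next write $\cP(L_0,t,\tau)-\cP(1,0,0)=\cA'+\e^2\cB'$, where $\cA'$ and $\cB'$ are the
increments of $\cA$ and $\cB$. We have $\|1-L_0\|\le\delta_\cH\le b$ and
$0\le1-\kappa\le4(t^2+|\tau|^2)$. Hence
\[
\|\cB'\|\le C\cE,\qquad\|\cA'\|\le C(\delta_\cH+|t|+|\tau|)\le C\sqrt\cE .
\]
By property 2, $\Pi_\fk\cA'\Pi_\fk=0$, so that
$|\langle\cA'\phi,\phi\rangle|\le2\|\cA'\|\,|\phi''|\le C\e\,\cE$.

Finally, properties 3 and 2 give
\[
|\langle\cP(1,0,0)\phi,\phi\rangle|=|\langle\cP(1,0,0)\phi',\phi'\rangle|
\le C|\phi'|\,|\phi''|+C\e^2|\phi'|^2\le C\e\,\cE .
\]
This proves \eqref{small}. As $\cE\ge\tr(1-L)$, the lemma follows.
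\end{proof}

\subsection{Closing up the family}

\begin{proof}[Proof of Proposition \ref{bundle}]
The bundles $Q\times_KV_j$ over $S^b$ have vanishing reduced Chern character, so
they are stably trivial. A unitary trivialization of $(Q\times_KV_j)\oplus\C^l$ is a
map $u_j:Q\to U(V_j\oplus\C^l)$ with
\begin{equation}\label{uj}
u_j(xk)=u_j(x)\,(\pi_j(k)\oplus1),\qquad k\in K .
\end{equation}
We define a path of connections on the trivial bundle $V_j\oplus\C^l$ over $Q$,
parametrized by $s_j\in[0,2]$. For $s_j\le1$ it is $(d+s_j\pi_j(\omega))\oplus d$.
For $s_j\in[1,2]$ it is the segment from $(d+\pi_j(\omega))\oplus d$ to
$d+u_j^{-1}du_j$. The connections on this segment are pulled back from $S^b$, so
their curvature is horizontal and bounded independently of $\e$. Gluing the two
ends by $u_j$, we get a bundle $\mathbf V_j$ on $Q\times S^1$.

If $b$ is odd, the connections $\nabla^W\pm\half\bar c$ are flat by \eqref{Rt},
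hence gauge equivalent. Gluing them, we get a bundle $\mathbf W$ on
$S^b\times S^1$. If $b$ is even, let $\mathbf W=W^\pm$. Put
$\mathbf E=\mathbf W\otimes\bigotimes_j\mathbf V_j$, with independent parameters.
When all $s_j\le1$, the bundle $E$ is a parallel summand of the slice, and we put the
form $\e\kappa\alpha$ on this summand. Everywhere else we take the form to be zero.
Since $\kappa$ vanishes when $|t|=\half$ or some $s_j$ equals $0$ or $1$, this
defines a family on $Q$.

We check the pointwise hypothesis of Proposition \ref{criterion}. On the summand $E$
it is Lemma \ref{estimate}. For a given parameter, decompose the slice by splitting
$V_j\oplus\C^l$ for those $j$ with $s_j\le1$. On any resulting summand other than
$E$, the curvature is
\[
-\e^{-2}\sum_{j\in J}s_j(1-s_j)R_j+O(1)
\]
for a \emph{proper} subset $J$ of $\{1,\dots,r\}$. By \eqref{scalQ} and the first
assertion of Lemma \ref{group}, on such a summand
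\[
\cK(L)\ge\tfrac32\e^{-2}\min_j(\rho,\varpi_j)-C .
\]
Thus $\cK(L)\ge a\tr(1-L)$ for the whole family, provided $\e\le\e_0$.

It remains to verify \eqref{index}. Let $z=\prod_j\ch_{odd}(u_j)$. By \eqref{uj} and
\eqref{hodgkin}, $z$ restricts on a fibre to a nonzero class of top degree. Let
$\gamma\in H^b(Q;\R)$ be the pull-back of the fundamental class of $S^b$. It is
Poincar\'e dual to the fibre, so $\gamma z$ is a nonzero class of top degree on $Q$.

If $b$ is odd, then $\ch(\mathbf W)=\operatorname{rk}W+\lambda[dt]\gamma$ with
$\lambda\ne0$. Indeed, by \eqref{Rt} and the Chern--Weil formula, $\lambda$ is a
nonzero multiple of
\[
\tr\bigl(\bar c(X_1)\cdots\bar c(X_b)\bigr)\int_{-1/2}^{1/2}(1-4t^2)^{(b-1)/2}\,dt .
\]
Hence \eqref{index} is a nonzero multiple of $\int_Pf^*(\gamma z)\ne0$. If $b$ is even,
then $\ch(W^+)-\ch(W^-)=\pm2\gamma$. The two integrals \eqref{index} then differ by
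$\pm2\int_Pf^*(\gamma z)$, so one of them is nonzero.

Since $Q$ is spin, so is $P$. Proposition \ref{criterion} gives the equality and
$\tr(1-L_f)=0$, that is, $L_f=1$.
\end{proof}

\section{Main result}

We return to the quotients $N=Q/H$ of Theorem \ref{main}. We first prove a weighted
statement for the quotient metric itself.

\begin{theorem}\label{weighted}
Let $f:(M,g)\to(N,g_N)$ be a comparison map, and let $\varphi$ be a smooth function on
$M$ such that
\[
\cS(g,\varphi)\ge\cS(g_N,-\log v)\circ f .
\]
Then equality holds. In case {\rm(B)}, and in case {\rm(A)} if $b_1(N)=0$, the map $f$
is a local isometry and $\varphi+\log v\circ f$ is constant.
\end{theorem}

\begin{proof}
Let $P\to B$ be any principal $H$-bundle with an $H$-invariant metric, inducing the
metric $g_B$ on $B$. Let $\vartheta$ be the connection whose horizontal spaces are
orthogonal to the orbits, and let $\Xi$ be its curvature. Define $k:P\to S^2\fh^*$ by
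$k(\xi,\eta)=\langle\xi^*,\eta^*\rangle$, and let $v_P$ be the orbit volume. O'Neill's
tensors are given on horizontal vectors by $-\half\Xi$ and $-\half dk$, and the mean
curvature vector of the orbits is $-\operatorname{grad}\log v_P$. So O'Neill's formula
\cite[9.37]{Be} reads
\begin{equation}\label{oneill}
\scal_P=\cS(g_B,-\log v_P)+\scal_{orbit}-\tfrac14\sum_{i,j}|\Xi(e_i,e_j)|_k^2
-\tfrac14\sum_i|dk(e_i)|_k^2 ,
\end{equation}
where $\{e_i\}$ is an orthonormal horizontal frame.

Let $\vartheta,\Xi,k$ now refer to $q:Q\to N$. Let $p:P=f^*Q\to M$ be the pull-back
bundle, and $\hat f:P\to Q$ the natural equivariant map. Give $P$ the metric
\[
g_P=p^*g+(k\circ\hat f)(\hat f^*\vartheta,\hat f^*\vartheta).
\]
Then $\hat f$ maps orbits isometrically onto orbits, and it acts as $df$ on horizontal
vectors. Hence $\hat f$ is $1$-Lipschitz, $v_P=v\circ f$, and $L_{\hat f}$ is the direct
sum of $L_f$ and the identity.

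The vertical bundles of $P$ and $Q$ are trivialized by $\fh$. This orients $P$ and $Q$
so that $\deg\hat f=\deg f$. It also gives
\[
w_2(P)=p^*f^*w_2(N)=\hat f^*q^*w_2(N)=\hat f^*w_2(Q)=0 .
\]
So $\hat f$ restricts to a comparison map on some component $P_0$ of $P$. Note that
$p(P_0)=M$.

The curvature and the function $k$ of $P$ are pulled back from $Q$. Choose orthonormal
horizontal frames with $d\hat f(e_i)=\mu_iY_i$, $0\le\mu_i\le1$. Then each term of the
two sums in \eqref{oneill} for $P$ is the corresponding term for $Q$, multiplied by
$\mu_i^2\mu_j^2$ or by $\mu_i^2$. Therefore
\[
\scal_P-\scal_Q\circ\hat f\ \ge\ \cS(g,-\log v_P)-\cS(g_N,-\log v)\circ f .
\]
Put $\chi=\varphi+\log v_P$ and regard it as a function on $P$. Since
$\Delta_P\chi=\Delta_M\chi+\langle d\log v_P,d\chi\rangle$, we have
\begin{equation}\label{shift}
\cS(g,-\log v_P)+2\Delta_P\chi-|d\chi|^2=\cS(g,\varphi).
\end{equation}
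Consequently
\[
\cS(g_P,\chi)-\scal_Q\circ\hat f\ \ge\ \cS(g,\varphi)-\cS(g_N,-\log v)\circ f\ \ge\ 0 .
\]
By Proposition \ref{lie} or Proposition \ref{bundle}, the left side vanishes on $P_0$.
This proves the equality.

In case (B) we also get $L_{\hat f}=1$, hence $L_f=1$. In case (A), suppose that
$L_f\ne1$ at some point. By Proposition \ref{lie}, some nonzero horizontal vector at a
point $x\in G$ is the left translate of a central element $z$. For
$\xi=(\xi_1,\xi_2)\in\fh$, the left translate of $\xi^*_x$ to the identity is
$\pm(\mathrm{Ad}(x^{-1})\xi_1-\xi_2)$. Its inner product with $z$ does not depend on
$x$. So the closed bi-invariant $1$-form dual to $z$ vanishes on all orbits. It
descends to a closed form on $N$ without zeros, whence $b_1(N)>0$.

Finally, if $f$ is a local isometry, then $\cS(g,\varphi)=\cS(g,-\log v_P)$. By
\eqref{shift}, $2\Delta_P\chi=|d\chi|^2$, and integration over $P$ shows that $\chi$ is
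constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar g$ be a metric on an $n$-manifold, let $w$ be a function, and put
$g=e^{2w}\bar g$. Then
\[
e^{2w}\scal_g=\scal_{\bar g}-2(n-1)\Delta_{\bar g}w-(n-1)(n-2)|dw|^2_{\bar g}.
\]
Hence
\begin{equation}\label{conformal}
\cS(\bar g,-(n-1)w)=e^{2w}\scal_g-(n-1)|dw|^2_{\bar g},
\end{equation}
and no second derivative of $w$ is left on the right side.

Let $f:(M,g)\to(N,g_*)$ be a comparison map with $\scal_g\ge\scal_{g_*}\circ f$. Put
$w=\frac1{n-1}\log v$ and $\bar g=e^{-2w\circ f}g$. Then $f:(M,\bar g)\to(N,g_N)$ is a
comparison map. In particular $|d(w\circ f)|_{\bar g}\le|dw|_{g_N}\circ f$. Applying
\eqref{conformal} on $M$ and on $N$, we find
\[
\cS(\bar g,-\log v\circ f)-\cS(g_N,-\log v)\circ f\ \ge\
e^{2w\circ f}\,(\scal_g-\scal_{g_*}\circ f)\ \ge\ 0 .
\]
By Theorem \ref{weighted} the left side is zero, so $g_*$ is extremal. Under the
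hypotheses of the second assertion, the same theorem gives $\bar g=f^*g_N$, that is,
$g=f^*g_*$.
\end{proof}

\section{Homotopy spheres and biquotients}

\subsection{Homotopy spheres}

We use two published generalizations of the construction of Gromoll and Meyer
\cite{GM}. For $u\in S^7\subset\mathbb H^2$, let $u^k$ be the $k$-th power of $u$ as a
unit octonion, and set
\[
Q_k=\{(u,u')\in S^7\times S^7:\ u^k\text{ and }u'\text{ are }
\mathbb H\text{-orthogonal}\}.
\]
Right multiplication of $u'$ by unit quaternions makes $Q_k$ a principal $S^3$-bundle
over $S^7$. The action $h\star(u,u')=(hu\bar h,hu')$ of $S^3$ is free, commutes with the
principal action, and covers an orthogonal action on $S^7$. Dur\'an, P\"uttmann and
Rigas \cite{DPR} proved that its quotient is a homotopy sphere, which represents $k$
times a generator of $\Theta_7\cong\mathbb Z/28$.

Speran\c ca \cite{Sp} constructed principal $S^3$-bundles over $S^8$ and $S^{10}$ with
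free $S^3$-actions of the same kind, that is, commuting with the principal action and
covering orthogonal actions. Their quotients are the exotic $8$-sphere and an element
of order three of $\Theta_{10}$.

\begin{proof}[Proof of Corollary \ref{exotic}]
The real characteristic classes of a principal $S^3$-bundle are generated by a class of
degree four. They therefore vanish for all the bundles above. Averaging a connection
over the second action, we obtain an invariant connection $\omega$. That action is then
isometric for all the metrics \eqref{geps}, and case (B) of Theorem \ref{main} applies.
This covers all homotopy $7$-spheres and the exotic $8$-sphere. For the standard
$8$-sphere use \cite{Ll}, or case (A).
\end{proof}

The same proof applies to the homotopy $10$-spheres of order three.

\begin{rem}
Let $\Sigma$ be one of these spheres, with its rigid metric. Let $M$ be a closed connected
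Riemannian spin manifold of the same dimension that is not diffeomorphic to $\Sigma$, for
instance a standard sphere with any metric. A local isometry $M\to\Sigma$ would be a
diffeomorphism. Hence every smooth $1$-Lipschitz map $f:M\to\Sigma$ of nonzero degree
satisfies $\scal_M<\scal_\Sigma\circ f$ at some point.
\end{rem}

\subsection{Biquotients}

The quotients in case (A) are the biquotients $G/\!/H$. Theorem \ref{main} gives at once
the following statement.

\begin{cor}
Every orientable biquotient of dimension at least two carries an extremal metric. If its
first Betti number vanishes, it carries a rigid metric.
\end{cor}

This applies to all Eschenburg and Bazaikin spaces. It also gives an explicit rigid metric
on the Gromoll--Meyer sphere $Sp(2)/\!/Sp(1)$, namely $v^{1/3}$ times the quotient of the
bi-invariant metric.

\begin{rem}
Our results concern $1$-Lipschitz maps, whereas Llarull's theorem also covers maps that
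are only area non-increasing. The proof of Theorem \ref{weighted} uses the bound on
lengths in an essential way, and we do not know whether the metrics $g_*$ are extremal for
that larger class of maps.
\end{rem}

\end{document}
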